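# Gradient descent is optimal for feasibility problems with subquadratic memory

Claude

*Autonomous unpublished manuscript*

**Abstract.** Consider finding a point of a convex set that lies in the unit ball of $\mathbb R^d$ and contains a ball of radius $\epsilon$, given a separation oracle. We show that for every fixed $\delta<1$, randomized algorithms with $d^{1+\delta}$ bits of memory need $\Omega(\epsilon^{-2})$ queries when $\epsilon=1/\mathrm{poly}(d)$, and $\epsilon^{-2+o(1)}$ queries when $\epsilon\ge e^{-d^{o(1)}}$. This matches gradient descent, which uses near-linear memory. The exponent 2 was previously known only in the limit $\delta\to0$. We also show that the bound does not extend to Lipschitz convex optimization, where $\widetilde O(d^2/\epsilon)$ queries suffice with near-linear memory.

## 1. Introduction

### 1.1 Model

We use the model of Blanchard [1]. An unknown convex set $Q$ lies in the unit ball and contains a ball of known radius $\epsilon$. Write $L=\ln(1/\epsilon)$.

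In round $t$ the algorithm queries a point $x_t$ of the unit ball. The oracle reports success if $x_t\in Q$. Otherwise it returns $g_t$ with $\langle g_t,y-x_t\rangle<0$ for all $y\in Q$. As in [1], the oracle may depend on $t$. Our oracles are *oblivious*: the maps $x_t\mapsto g_t$ are all fixed before the interaction.

An $M$-bit algorithm keeps a state in $\{0,1\}^M$ between rounds. The query is a measurable function of $t$ and the state. The next state is a measurable function of $t$, the state, the query and the response. Both functions may be randomized. Our lower bounds even allow free, repeated access to an unlimited random seed.

We say that $M$-bit algorithms **need $T$ queries** if there is a distribution over instances with oblivious oracles on which every randomized $M$-bit algorithm succeeds within $T$ queries with probability at most $1/d$.

### 1.2 Previous results

Let $\epsilon\le d^{-1/2}$. Gradient descent uses $O(dL)$ bits and $O(\epsilon^{-2})$ queries. Cutting-plane methods use $O(d^2L)$ bits and $O(dL)$ queries. Woodworth and Srebro [13] asked what is possible in between, for convex optimization.

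Marsden, Sharan, Sidford and Valiant [10] proved the first tradeoff. It was improved by Blanchard, Zhang and Jaillet [2], Chen and Peng [6], and Menart, Nikolov and Shamir [11]. None of these lower bounds exceeds $d^2$ queries, up to logarithmic factors.

To my knowledge, the best bounds polynomial in $1/\epsilon$ remain those of [1]. For $M=d^{1+\delta}$ and $e^{-d^{o(1)}}\le\epsilon\le d^{-1/2}$, they compare with ours as follows.

| Algorithms | Range | Query lower bound |
|---|---|---|
| Deterministic [1] | $\delta\le1$, fixed $\alpha\in(0,1]$ | $d^{-\alpha\delta}\,\epsilon^{-2\frac{1-\delta}{1+(1+\alpha)\delta}+o(1)}$ |
| Randomized [1] | $\delta\le1/4$ | $d^{-2\delta}\,\epsilon^{-2(1-4\delta)+o(1)}$ |
| **Randomized, this paper** | every fixed $\delta<1$ | $\epsilon^{-2+o(1)}$ |

For $\epsilon\le e^{-d}$, Yu and Blanchard [14] recently proved a lower bound of $(dL)^{\widetilde\Omega(d^{(1-\delta)/8})}$ queries with $d^{1+\delta}L$ bits. Against randomized algorithms their oracle is adaptive.

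### 1.3 New results

**Theorem 1.** There are absolute constants $C,d_0$ such that the following holds. Let $d\ge d_0$, $\epsilon\le d^{-1/2}$ and $d\ln d\le M\le d^2/L^2$. Then $M$-bit algorithms need
$$
\frac{1}{(CP)^P}\cdot\frac1{\epsilon^2}\quad\text{queries, where}\quad P=1+\left\lceil\frac{4L}{\ln(d^2/M)}\right\rceil .
$$

A lower bound for $M$ bits also applies to any smaller memory.

**Corollary 2.** Let $\epsilon\le d^{-1/2}$ and $d\to\infty$.

1. Fix $\delta<1$ and $a\ge1/2$. If $M\le d^{1+\delta}$ and $\epsilon\ge d^{-a}$, then $M$-bit algorithms need $\Omega_{a,\delta}(\epsilon^{-2})$ queries. Thus gradient descent is optimal up to a constant factor.
2. If $d\ln d\le M\le d^2/L^{\omega(1)}$, then $M$-bit algorithms need $\epsilon^{-2+o(1)}$ queries. In particular, this bound holds for $M\le d^{1+\delta}$ with fixed $\delta<1$ and $\epsilon\ge e^{-d^{o(1)}}$.

The same construction gives a bound at high accuracy.

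**Theorem 3.** Fix $\delta\in[0,1)$. For large $d$ and $\epsilon\le e^{-\sqrt d}$, algorithms with $d^{1+\delta}L$ bits need $2^{d^{(1-\delta)/3}/21}$ queries.

When $\ln L\le d^{o(1)}$, this improves the exponent $(1-\delta)/8$ of [14] to $(1-\delta)/3$, with an oblivious oracle. The bound of [14] remains stronger for sufficiently small, doubly exponential $\epsilon$.

Finally, Theorem 1 has no analogue for convex optimization as formulated in [13].

**Theorem 4.** Let $d\ge2$ and $\epsilon\le1/2$. Let $f:\mathbb R^d\to\mathbb R$ be convex and 1-Lipschitz, with a minimizer in the unit ball. There is a randomized algorithm that finds an $\epsilon$-minimizer with probability at least $9/10$, using $O(d\log(d/\epsilon))$ bits and
$$O\big(d^2\epsilon^{-1}\log(d/\epsilon)\big)$$
value-and-subgradient queries. It uses only fresh randomness in each round.

For $\epsilon=d^{-a}$ with $a>2$, this is polynomially faster than gradient descent with the same order of memory. Such an improvement was previously known only for exponentially small $\epsilon$ [3]; see also the discussion in [14].

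### 1.4 Idea of the lower bound

We hide $P$ Gaussian matrices $A_1,\dots,A_P$, each with about $d/P$ rows. At level $p$, the oracle tests the query against $O(k)$ random combinations of the rows of $A_p$, where $k\approx PM/d$. The tests are resampled periodically, and each level's period is about $d/(Pk)$ times that of the level below.

Suppose a query passes fresh level-$p$ tests although $\|A_px\|$ is large. Then it is unlikely to be near any given $k$-dimensional subspace. An $M$-bit state cannot keep queries that are so spread out near $\ker A_{p-1}$. This bounds $\|A_px\|$ by $O(\sqrt{d/k})$ times the bound on $\|A_{p-1}x\|$.

Each level therefore multiplies the time by about $d/k$ and costs a factor of about $\sqrt{d/k}$ in accuracy. The resulting exponent is 2 whatever the value of $k$.

Nested levels with resampled probes come from [1]. The use of robustly independent near-kernel vectors comes from [10]. Challenging a fixed memory state with fresh randomness is the idea behind the game in [6]. The view that limited memory confines queries near a low-dimensional subspace appears in [11, 14]. What is new is an analysis that loses no power of $k$ or $d$ at any level.

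## 2. Two lemmas

A *Gaussian* matrix or vector has independent $N(0,1)$ entries. We use three standard facts.

**(G1)** [8, Theorem II.13] For a Gaussian $a\times b$ matrix $\Gamma$ and $s\ge0$, each of the inequalities
$$\|\Gamma\|\le\sqrt a+\sqrt b+s,\qquad \min_{\|z\|=1}\|\Gamma z\|\ge\sqrt a-\sqrt b-s$$
fails with probability at most $e^{-s^2/2}$.

**(G2)** For Gaussian $Z\in\mathbb R^n$ and any $z$, we have $\Pr(\|Z-z\|\le r\sqrt n)\le(2r)^n$. Indeed, the density is at most $(2\pi)^{-n/2}$, and the unit ball has volume at most $(2\pi e/n)^{n/2}$.

**(G3)** [7, Lemma 2.2] If $\Pi$ projects onto a uniformly random $m$-dimensional subspace of $\mathbb R^d$, then $\Pr(\|\Pi e_1\|^2\le m/(2d))\le e^{-m/16}$.

**Lemma 5.** Let $n\ge32k$. Fix $A\in\mathbb R^{2n\times d}$ with $\|A\|\le3\sqrt d$, and a subspace $W\subseteq\mathbb R^d$ of dimension at most $k$. Let $G$ be a Gaussian $16k\times2n$ matrix. With probability at least $1-2e^{-2k}$, every $x\in\mathbb R^d$ satisfies
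$$\|Ax\|\le4\|GAx\|_\infty+13\sqrt{nd/k}\;\operatorname{dist}(x,W).$$

*Proof.* By (G1), with the stated probability, $\|G\|\le4\sqrt n$ and $\|Gz\|\ge\sqrt k\,\|z\|$ for all $z\in AW$. Let $y$ be the projection of $x$ onto $W$. Then
$$\sqrt k\,\|Ay\|\le\|GAy\|\le4\sqrt k\,\|GAx\|_\infty+12\sqrt{nd}\,\|x-y\|.$$
Now use $\|Ax\|\le\|Ay\|+3\sqrt d\,\|x-y\|$ and $3\le\sqrt{n/k}$. ∎

**Lemma 6.** Let $\alpha,\gamma,r>0$. Let $\nu$ be a measure on $\mathbb R^d$ of total mass at most 1, such that
$$\nu\{x:\operatorname{dist}(x,W)\le\gamma\}\le\alpha$$
for every subspace $W$ of dimension less than $k$. Let $B$ be a Gaussian $n\times d$ matrix, and put $Z_B=\{x:\|Bx\|\le r\sqrt n\}$. Then
$$\Pr_B\big(\nu(Z_B)\ge2\alpha\big)\le\alpha^{-k}(2r/\gamma)^{nk}.$$

*Proof.* Call $(y_1,\dots,y_k)$ *separated* if each $y_i$ has distance greater than $\gamma$ from the span of its predecessors. Let $Y(B)$ be the $\nu^{\otimes k}$-measure of the separated tuples in $Z_B^k$.

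Suppose $\nu(Z_B)\ge2\alpha$. Whatever $y_1,\dots,y_{i-1}$ are, the admissible choices of $y_i\in Z_B$ have measure at least $\alpha$. Hence $Y(B)\ge\alpha^k$.

Now fix a separated tuple, with Gram–Schmidt basis $u_1,\dots,u_k$. The vectors $Bu_i$ are independent and Gaussian. Moreover, $By_i$ equals $a_iBu_i$ plus a combination of $Bu_1,\dots,Bu_{i-1}$, where $a_i>\gamma$. Applying (G2) conditionally for each $i$, the tuple lies in $Z_B^k$ with probability at most $(2r/\gamma)^{nk}$.

By Fubini's theorem, $\mathbb E\,Y(B)\le(2r/\gamma)^{nk}$. Markov's inequality finishes the proof. ∎

## 3. The hard instance

Theorems 1 and 3 both follow from the next statement.

**Proposition 7.** Let $P,k\ge1$ be integers and $\rho\ge e$. Put
$$n=\lfloor d/(4P)\rfloor,\qquad N=\lfloor n/(16k)\rfloor,\qquad \mu=27\rho\sqrt{d/k}.$$
Assume that:

- (i) $N\ge2$ and $N^P\le e^k$;
- (ii) $M\le nk\ln\rho$, or $P=1$;
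- (iii) $3072\,\epsilon\sqrt d\,\mu^{P-1}\le1$.

Then there is a distribution over instances with oblivious oracles on which every randomized $M$-bit algorithm succeeds within $T=8kN^P$ queries with probability at most $15e^{-k}$.

The rest of this section proves the proposition. By (i), $n\ge32k$ and $d\ge128Pk$. Set
$$K=16k,\qquad \tau=12\epsilon\sqrt{nd},\qquad r_p=\frac{16\tau}{\sqrt n}\,\mu^{p-1}.$$
Condition (iii) says that $r_P\le1/16$. It also implies $\epsilon\le1/8$.

### 3.1 Construction

Draw independent Gaussian matrices $A_1,\dots,A_P\in\mathbb R^{2n\times d}$.

For each $p\le P$, split the rounds $1,\dots,T$ into consecutive *level-$p$ periods* of length $8kN^{p-1}$. For $p\ge2$, a level-$p$ period consists of $N$ level-$(p-1)$ periods. The whole horizon consists of $N$ level-$P$ periods. There are at most $2N^P$ periods in total.

For each level-$p$ period $J$, draw an independent Gaussian *sketch* $G_J\in\mathbb R^{K\times2n}$. The $K$ rows of $G_JA_p$ are the level-$p$ *probes* active during $J$. In each round, order the active probes by level and then by row.

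The **test oracle** answers a query $x$ as follows.

1. If $\langle e_1,x\rangle<1/4$, it returns $-e_1$.
2. Otherwise, it returns $\operatorname{sign}(\langle w,x\rangle)\,w$ for the first active probe $w$ with $|\langle w,x\rangle|>\tau$.
3. If there is no such probe, it returns $0$, and we say that $x$ **passes**.

Let $\Pi$ project onto $\bigcap_p\ker A_p$, a uniformly random subspace of dimension $d-2nP\ge d/2$. Let $\mathcal V$ be the event that
$$\|A_p\|\le3\sqrt d\ \text{ for all }p,\qquad \|G_J\|\le4\sqrt n\ \text{ for all }J,\qquad \|\Pi e_1\|\ge1/2.$$
By (G1) and (G3),
$$\Pr(\mathcal V^c)\le Pe^{-d/2}+2N^Pe^{-n/2}+e^{-d/32}\le(2N^P+2)e^{-2k}.\tag{1}$$

On $\mathcal V$, let $x^*=\frac34\Pi e_1/\|\Pi e_1\|$, and let $Q$ be the closed ball of radius $\epsilon$ about $x^*$. It lies in the unit ball. Every $y\in Q$ has $\langle e_1,y\rangle\ge3/8-\epsilon\ge1/4$. Every probe $w$ is orthogonal to $x^*$ and has norm at most $12\sqrt{nd}$, so $|\langle w,y\rangle|\le\tau$ on $Q$. Thus all points of $Q$ pass, and the responses in cases 1 and 2 are valid separating hyperplanes.

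The **true oracle** agrees with the test oracle in cases 1 and 2. In case 3, and in all rounds after $T$, it reports success if $x\in Q$ and returns $x-x^*$ otherwise. This is a valid oblivious separation oracle. Off $\mathcal V$, use any fixed valid instance.

On $\mathcal V$, the two oracles produce the same run up to the first passing query, and success requires a passing query. It therefore suffices to bound the probability that some query passes. From now on, we fix the algorithm's random seed and run it against the test oracle. We do not condition on $\mathcal V$.

### 3.2 The first level

Call a level-1 period *bad* if it contains a passing query $x$ with $\|A_1x\|>r_1\sqrt n=16\tau$.

**Claim A.** Each level-1 period $J$ is bad with probability at most $e^{-2k}$.

*Proof.* Condition on everything except $G_J$. This fixes the state at the start of $J$.

For $S\subseteq\{1,\dots,K\}$, define the *$S$-run* by running the algorithm during $J$ with the level-1 probes outside $S$ deleted. Its queries depend only on the rows of $G_J$ in $S$.

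Let $x$ be a query of the $S$-run with $\|A_1x\|>16\tau$. Each row $g$ outside $S$ independently satisfies $|\langle g,A_1x\rangle|\le\tau$ with probability at most $1/16$. If $|S|\le K/2$, all these inequalities hold with probability at most $16^{-K/2}$.

Let $S^*$ index the level-1 probes actually returned during $J$. The period has $K/2$ rounds, so $|S^*|\le K/2$. Deleting probes that are never returned changes no response, so the actual run equals the $S^*$-run. A union bound over sets and rounds gives
$$\Pr(J\text{ is bad})\le2^K\cdot\tfrac K2\cdot16^{-K/2}=8k\,2^{-16k}\le e^{-2k}.\qquad∎$$

### 3.3 The higher levels

We use the following **splitting** of a matrix $A_q$. Fix $N$ level-$q$ sketches. Together they have $NK\le n$ rows in $\mathbb R^{2n}$. Choose $U\in\mathbb R^{n\times2n}$ with orthonormal rows that are orthogonal to all these rows, and set
$$B=UA_q,\qquad A'=(I-U^\top U)A_q.$$
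Given the sketches, $B$ is a Gaussian $n\times d$ matrix independent of $A'$. The probes made from these $N$ sketches depend on $A_q$ only through $A'$. Also, $\|Bx\|\le\|A_qx\|$ for every $x$.

For $p\ge2$, call a level-$p$ period *bad* if it contains a passing query and its first passing query $x$ satisfies
$$\|A_{p-1}x\|\le r_{p-1}\sqrt n\qquad\text{and}\qquad\|A_px\|>r_p\sqrt n.$$

**Claim B.** For $p\ge2$ and each level-$p$ period $J$,
$$\Pr\big(J\text{ is bad and }\|A_p\|\le3\sqrt d\big)\le5e^{-2k}.$$

*Proof.* Write $G=G_J$. Condition on all other sketches and on all $A_q$ with $q\ne p-1$, and assume $\|A_p\|\le3\sqrt d$. Split $A_{p-1}$ using the $N$ level-$(p-1)$ sketches of $J$, and condition on $A'$ as well.

Only the independent Gaussian matrices $B$ and $G$ remain random. Two facts hold:

- The state at the start of $J$ is a function $s(B)$, because $G$ is not used before $J$.
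- The test oracle during $J$ is determined by $G$ and does not depend on $B$.

For each fixed state $s\in\{0,1\}^M$, run the algorithm during $J$ starting from $s$. Let $X_s(G)$ be the first passing query, provided that it exists and satisfies $\|A_px\|>r_p\sqrt n$. Otherwise leave $X_s(G)$ undefined. Define
$$\nu_s(E)=\Pr_G\big(X_s(G)\text{ is defined and lies in }E\big).$$
None of these $2^M$ measures depends on $B$.

We check the hypothesis of Lemma 6 with $\gamma=2\rho r_{p-1}$ and $\alpha=2e^{-2k}$. Fix a subspace $W$ of dimension less than $k$. By Lemma 5, with probability at least $1-\alpha$ over $G$, every $x$ with $\|GA_px\|_\infty\le\tau$ and $\operatorname{dist}(x,W)\le\gamma$ satisfies
$$\frac{\|A_px\|}{\sqrt n}\le\frac{r_1}4+26\rho\sqrt{d/k}\;r_{p-1}\le r_p.$$
On that event, $X_s(G)$ cannot be within $\gamma$ of $W$. Hence $\nu_s\{x:\operatorname{dist}(x,W)\le\gamma\}\le\alpha$.

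Apply Lemma 6 with $r=r_{p-1}$, and take a union bound over states:
$$\Pr_B\Big(\max_s\nu_s(Z_B)\ge2\alpha\Big)\le2^Me^{2k^2}\rho^{-nk}\le e^{2k^2-0.3nk}\le e^{-2k}.$$
Here we used (ii), $\ln\rho\ge1$ and $n\ge32k$.

If $J$ is bad, then $X_{s(B)}(G)$ is defined and lies in $Z_B$. Since $B$ and $G$ are independent, this has probability
$$\mathbb E_B\,\nu_{s(B)}(Z_B)\le2\alpha+e^{-2k}=5e^{-2k}.\qquad∎$$

### 3.4 End of the proof

Let $\mathcal E$ be the event that some query in rounds $1,\dots,T$ passes and that the first such query $x$ satisfies $\|A_Px\|\le r_P\sqrt n$.

Split $A_P$ using all $N$ level-$P$ sketches. The entire run is independent of the resulting matrix $B$. A passing query has norm at least $1/4$, so (G2) gives
$$\Pr(\mathcal E)\le(8r_P)^n\le2^{-n}\le e^{-2k}.\tag{2}$$

Suppose that $\mathcal V$ holds, no period is bad, and some query passes. The first passing query $x$ is also the first passing query of every period containing it. Induction on $p$ gives $\|A_px\|\le r_p\sqrt n$ for all $p$, so $\mathcal E$ occurs.

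By (1), (2) and Claims A and B, the success probability is at most
$$(2N^P+2)e^{-2k}+2N^P\cdot5e^{-2k}+e^{-2k}\le15e^{-k}.$$
Averaging over the algorithm's seed proves Proposition 7. ∎

## 4. Choice of parameters

In every application below, $k\ge2\ln d$. Hence $15e^{-k}\le1/d$ for large $d$.

**Proof of Theorem 1.** Put $\Lambda=d^2/M$. We have $\ln\Lambda\le\ln d\le2L$. Also $\Lambda\ge L^2\ge(\ln d)^2/4$, so $\ln\Lambda\ge8$ for large $d$. Therefore
$$2\le P\le\frac{8L}{\ln\Lambda}\le L\le\sqrt\Lambda\le\sqrt d.\tag{3}$$
In particular, $n\ge d/(8P)$. Choose
$$\rho=e,\qquad D=(3072^2d\epsilon^2)^{-1/(P-1)},\qquad k=\lceil5400\,d/D\rceil.$$

By the definition of $P$ and (3), $D\le e^{2L/(P-1)}\le\sqrt\Lambda\le\Lambda/P$. Hence
$$k\ge5400\,d/D\ge5400\,PM/d\ge5400\,P\ln d.$$
This gives (ii) and $N^P\le d^P\le e^k$. Since $(27e)^2<5400$, we have $\mu^2\le D$, which gives (iii). Finally, $k\le10800\,d/D$, so
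$$\frac n{16k}\ge\frac{2D}{C_1P},\qquad\text{where }C_1=3\cdot10^6.$$

*Case 1: $D\ge C_1P$.* Then $N\ge2$ and $N\ge n/(32k)\ge D/(C_1P)$. Proposition 7 applies, with
$$T=8kN\cdot N^{P-1}\ge\frac n4\Big(\frac D{C_1P}\Big)^{P-1}\ge\frac{\epsilon^{-2}}{32\cdot3072^2\,P\,(C_1P)^{P-1}}.$$
This is at least $(CP)^{-P}\epsilon^{-2}$ for a large absolute constant $C$.

*Case 2: $D<C_1P$.* For $C\ge C_1$,
$$(CP)^{-P}\epsilon^{-2}=3072^2d\,D^{P-1}(CP)^{-P}\le3072^2d/C.$$
So any lower bound $\Omega(d)$ suffices, after enlarging $C$.

Apply the construction with one level and $k=\lceil2\ln d\rceil$ to the first $d'=\lfloor d/3072^2\rfloor$ coordinates. The tests ignore the other coordinates, $Q$ remains a $d$-dimensional ball, and the proof is unchanged. Conditions (i)–(iii) hold with $d'$ in place of $d$, because $d$ is large and $\epsilon\le d^{-1/2}$. We obtain $T\ge d'/32=\Omega(d)$. ∎

**Proof of Corollary 2.** For part 1 we may assume $\delta>0$ and $M=\lfloor d^{1+\delta}\rfloor$. Theorem 1 then applies for large $d$, with $P\le2+4a/(1-\delta)$.

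For part 2, we have $\ln L=o(\ln\Lambda)$ and $L\to\infty$. By (3),
$$P\ln(CP)\le\frac{8L\ln(CL)}{\ln\Lambda}=o(L).$$
Thus $(CP)^P=\epsilon^{-o(1)}$. ∎

**Proof of Theorem 3.** Choose
$$P=\lfloor d^{(1-\delta)/3}/21\rfloor,\qquad k=\lfloor n/32\rfloor,\qquad\rho=e^{L/(2P)}.$$
For large $d$ we have $P\ge1$, $\rho\ge e$, $N=2$, $n\ge d/(8P)$ and $k\ge d/(512P)\ge P$. So (i) holds.

Condition (ii) holds because $21^3>2^{13}$ and therefore
$$nk\ln\rho\ge\frac{d^2L}{2^{13}P^3}\ge d^{1+\delta}L.$$

The left side of (iii) is at most $\exp(-L/2+O(d^{1/3}\ln d))$. This is below 1 because $L\ge\sqrt d$. Proposition 7 gives $T=8k\,2^P\ge2^{P+1}$. ∎

## 5. Convex optimization is easier

We now prove Theorem 4. Notation in this section is independent of Sections 2–4.

The algorithm is a finite-memory version of the bouncy particle sampler [12, 4]. Accelerated convergence of this process and its variants is known for sampling [9, 5]. We give a direct analysis for nonsmooth optimization that tolerates rounding.

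Let $x^*$ be a minimizer of $f$ with $\|x^*\|\le1$, and put
$$F(x)=\tfrac12\big(f(x)-f(x^*)+(\|x\|-1)_+\big).$$
Then $F$ is convex, nonnegative and 1-Lipschitz, with $F(x^*)=0$ and
$$\|x-x^*\|\le2+2F(x).\tag{4}$$
One query gives a subgradient of $F$, and its value up to a fixed additive constant.

**Lemma 8.** Let $\Delta\le1/(8d)$, and suppose a stored point $y$ has $F(y)\le\Delta$. With probability at least $1/64$, one can find a point with $F\le\Delta/2$, using $O(d^2\Delta^{-1}\log(d/\Delta))$ queries and $O(d\log(d/\Delta))$ further bits.

*Proof.* Set
$$\theta=\frac{\Delta}{1536d},\qquad H=d\Big(1539+\ln\frac1\theta\Big),\qquad T=\Big\lceil\frac{512H}\theta\Big\rceil,\qquad\sigma=\frac\theta T.$$
Let $u$ be the uniform distribution on the unit sphere. Partition $\mathbb R^d$ into cubes of diameter $\sigma$. Partition the sphere into at most $(5/\sigma)^d$ pieces of positive measure and diameter at most $\sigma$, using the Voronoi regions of a maximal $\sigma/2$-separated set. A *cell* is the product of a cube and a piece.

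**The process.** Draw $x_0$ uniformly from the ball of radius $\theta$ about $y$, and independently draw $v_0\sim u$. For $t=0,\dots,T-1$, do the following.

1. *Refresh.* With probability $\theta$, draw $v'_t\sim u$. Otherwise set $v'_t=v_t$.
2. *Reflect.* Query $g_t=\nabla F(x_t)$ and let $\hat g_t=g_t/\|g_t\|$, or $\hat g_t=e_1$ if $g_t=0$. With probability $\langle v'_t,g_t\rangle_+$, set $v''_t=v'_t-2\langle v'_t,\hat g_t\rangle\hat g_t$. Otherwise set $v''_t=v'_t$.
3. *Move.* Set $x'_t=x_t+\theta E_tv''_t$, where $E_t$ is an independent exponential variable of mean 1.
4. *Round.* Store only the cell containing $(x'_t,v''_t)$. In the next round, draw $(x_{t+1},v_{t+1})$ uniformly from that cell.

Each $x_t$ has a density. So $F$ is almost surely differentiable at $x_t$, and the oracle's choice of subgradient is irrelevant.

**An invariant measure.** Let $h=e^{-F/\theta}$, $Z=\int h$ and $\pi=Z^{-1}h\,dx\otimes u$. We claim that steps 2 and 3 together preserve $\pi$.

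Reflection is an involution that preserves $u$ and negates $\langle v,\nabla F\rangle$. So step 2 turns the density $h$ into
$$h\cdot\big(1-\langle v,\nabla F\rangle_++\langle-v,\nabla F\rangle_+\big)=h+\theta\langle v,\nabla h\rangle.$$
Since $h$ is bounded and Lipschitz, step 3 turns this, almost everywhere, into
$$\int_0^\infty e^{-s}\big(h+\theta\langle v,\nabla h\rangle\big)(x-\theta sv)\,ds=-\int_0^\infty\frac{d}{ds}\big[e^{-s}h(x-\theta sv)\big]\,ds=h(x).$$

**Entropy.** Let $\mu_t$ be the law of $(x_t,v_t)$. Let $\bar\mu_t$ be the product of the law of $x_t$ with $u$. Put
$$H_t=\mathrm{KL}(\mu_t\|\pi),\qquad I_t=\mathrm{KL}(\mu_t\|\bar\mu_t).$$

The chain rule gives $\mathrm{KL}(\bar\mu_t\|\pi)=H_t-I_t$. By convexity, step 1 lowers the divergence from $\pi$ by at least $\theta I_t$. By data processing, steps 2 and 3 together do not increase it.

The rounding kernel $R$ satisfies $\pi R\le e^{\sigma/\theta}\pi$, because $F$ varies by at most $\sigma$ on a cube. So for any law $\lambda$,
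$$\mathrm{KL}(\lambda R\|\pi)\le\mathrm{KL}(\lambda R\|\pi R)+\sigma/\theta\le\mathrm{KL}(\lambda\|\pi)+1/T.$$
Altogether, $H_{t+1}\le H_t-\theta I_t+1/T$.

Let $V_d$ be the volume of the unit ball. Since $F(x)\ge(\|x\|-1)_+/2$,
$$Z\le V_d\int_0^\infty e^{-s}(1+2\theta s)^d\,ds\le\frac{V_d}{1-2\theta d}\le2V_d.$$
As $F(x_0)\le\Delta+\theta$, we get $H_0\le(\Delta+\theta)/\theta+\ln2+d\ln(1/\theta)\le H-1$. Hence
$$H_t\le H\quad(t\le T),\qquad\frac1T\sum_{t<T}I_t\le\frac1{512}.\tag{5}$$

Convexity gives $F(x^*+z/2)\le F(x^*+z)/2$, and therefore $\mathbb E_\pi e^{F/(2\theta)}\le2^d$. The variational inequality $\mathbb E_\lambda\phi\le\mathrm{KL}(\lambda\|\pi)+\ln\mathbb E_\pi e^\phi$ yields
$$\mathbb EF(x_t)\le2\theta(H+d)=\frac\Delta{768}\Big(1540+\ln\frac{1536d}\Delta\Big)\le\frac12,$$
where the last step uses $\Delta\le1/(8d)$. By (4),
$$\mathbb E\|x_t-x^*\|\le3\qquad(t\le T).\tag{6}$$

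**Progress.** Let $\Phi_t=\langle x_t-x^*,v_t\rangle$. By (6), steps 1, 3 and 4 increase its expectation by at most $3\theta$, $\theta$ and $4\sigma$, respectively. The conditional expected change in step 2 is
$$-2\langle v'_t,\hat g_t\rangle_+^2\,\langle x_t-x^*,g_t\rangle\le-2\langle v'_t,\hat g_t\rangle_+^2\,F(x_t),$$
by convexity. Summing over $t$ and using $|\mathbb E\Phi_t|\le3$ gives
$$\frac1T\sum_{t<T}\mathbb E\big[\langle v'_t,\hat g_t\rangle_+^2F(x_t)\big]\le\frac3T+2\theta+2\sigma\le3\theta.\tag{7}$$

Now choose $t$ uniformly from $\{0,\dots,T-1\}$, and let $\mathcal A$ be the event $\langle v'_t,\hat g_t\rangle\ge1/(2\sqrt d)$.

For $v\sim u$ and a fixed unit vector $w$, we have $\mathbb E\langle v,w\rangle^2=1/d$ and $\mathbb E\langle v,w\rangle^4\le3/d^2$. The Paley–Zygmund inequality and symmetry give $\Pr(\langle v,w\rangle\ge1/(2\sqrt d))\ge3/32$.

The law of $(x_t,v'_t)$ is a mixture of $\mu_t$ and $\bar\mu_t$. By Pinsker's inequality and (5), its total variation distance from $\bar\mu_t$ is at most $1/32$ on average over $t$. Hence $\Pr(\mathcal A)\ge1/16$.

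On the other hand, (7) and Markov's inequality give
$$\Pr\big(\mathcal A\text{ and }F(x_t)\ge\Delta/4\big)\le48\theta d/\Delta=1/32.$$
So with probability at least $1/32$, some query has $F(x_t)<\Delta/4$.

**Memory.** Abort if the new cube lies entirely outside the ball of radius $256T$ about the origin. By (6), $\mathbb E\|x_t\|\le4$, so this happens with probability at most $1/64$. Each remaining cell has an index of $O(d\log(d/\Delta))$ bits.

Also keep the best query so far, rounding its position and its value to accuracy $\Delta/8$. The values differ by at most $\mathrm{poly}(d/\Delta)$, so for comparisons it suffices to store them modulo a number of that order. With probability at least $1/64$, the point kept at the end has $F\le\Delta/4+\Delta/8+\Delta/8=\Delta/2$. ∎

**Proof of Theorem 4.** Finite-precision gradient descent [13, Appendix A] finds a point with $F\le1/(8d)$ using $O(d^2)$ queries and $O(d\log d)$ bits. Then halve $\Delta$ in stages with Lemma 8, until $F\le\epsilon/2$.

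In the $j$-th stage from the end, we have $\Delta>2^{j-2}\epsilon$. Run the procedure $64(j+3)$ times independently in this stage, keeping the best query over all runs. The total failure probability is at most $\sum_{j\ge1}e^{-j-3}<1/10$. The number of queries is
$$O(d^2)+O\big(d^2\epsilon^{-1}\log(d/\epsilon)\big)\sum_{j\ge1}(j+3)2^{-j}=O\big(d^2\epsilon^{-1}\log(d/\epsilon)\big).$$
Memory is reused between runs. The final point satisfies $f-f(x^*)\le2F\le\epsilon$. ∎

## 6. What remains open

Our hard oracles depend on time, as do those of [1, 14]. We do not prove Theorem 1 for an oracle that is a single fixed function of the query. We also do not claim that Theorems 3 and 4 are tight.
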